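\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\e}{e}
\newcommand{\floor}[1]{\left\lfloor #1 \right\rfloor}
\newcommand{\norm}[1]{\left\| #1 \right\|}

\begin{document}

\title[Pseudorandomness of automatic sequences along polynomials]{Pseudorandomness of automatic sequences along polynomials begins in degree three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Thue--Morse sequence, the Rudin--Shapiro sequence and all other automatic sequences orthogonal to periodic ones are shown to be pseudorandom, in the sense of Mauduit and S\'ark\"ozy, along every polynomial of degree at least three. Their correlations of each order have a power saving, uniformly in all lags. Along a quadratic polynomial no automatic sequence is pseudorandom. For the Thue--Morse sequence along squares, the correlation measure of order $k$ is $o(N)$ exactly when $k=2$ or $k$ is odd. This decides every case of a conjecture of Winterhof.
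\end{abstract}

\maketitle

\section{Introduction}
Sampling an automatic sequence along a polynomial is expected to destroy its structure. Normality expresses this for terms at bounded distance from each other. Pseudorandomness asks for much more, namely independence at all distances. We determine the degrees in which it holds.

We write $\N=\{0,1,\ldots\}$, $[N]=\{0,\ldots,N-1\}$ and $\e(x)=\exp(2\pi ix)$. The fractional part of $x$ is $\{x\}$, and its distance to $\Z$ is $\norm{x}$. The symbol $\E$ stands for an average or an expectation. The parameter $N$ is always large, and $c$ denotes positive constants that may change from line to line. Throughout, $P$ is a fixed polynomial of degree $d\ge2$ with $P(\N)\subseteq\N$.

\subsection{Automatic and Digital Sequences}
A complex sequence is \emph{$q$-automatic} if a finite automaton computes its $n$-th term from the base $q$ digits of $n$; see \cite{AS}. We call it \emph{uniform} if its product with every periodic sequence has mean value zero.

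The main examples come from the \emph{digital functions} of \cite{Mu}. These are the functions
\[
b(n)=\sum_{j\in\Z}F(\varepsilon_{j+m-1}(n),\ldots,\varepsilon_j(n)),
\]
where the $\varepsilon_j(n)$ are the base $q$ digits of $n$ (zero for $j<0$), $F$ has values in $\N$, and $F(0,\ldots,0)=0$. They are automatic modulo any integer. The sum of digits is digital, and so is the number of blocks $11$. In base $2$ their parities give the Thue--Morse sequence $t$ and the Rudin--Shapiro sequence. We take both with values $\pm1$. Both are uniform by Lemma~\ref{le:digital}.

\begin{definition}[Mauduit and S\'ark\"ozy \cite{MS1}]
The \emph{correlation measure of order $k$} of $u\colon\N\to\{\pm1\}$ is
\[
C_k(u,N)=\max\Big|\sum_{n<M}u(n+D_1)\cdots u(n+D_k)\Big|,
\]
where the maximum is over all $M$ and all lags $0\le D_1<\dots<D_k\le N-M$. The \emph{combined measure} $Q_k(u,N)\ge C_k(u,N)$ is obtained by also letting $n$ run through any arithmetic progression in $[M]$. We call $u$ \emph{pseudorandom} if $Q_k(u,N)=o(N)$ for every $k$.
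\end{definition}

Automatic sequences themselves have $C_2\gg N$; see \cite{MS2,MW}.

\subsection{Main Results}
Gelfond's third problem \cite{Ge} asks for the distribution of the sum of digits of $P(n)$ in residue classes. It was solved for squares by Mauduit and Rivat \cite{MR}, for large prime bases by Drmota, Mauduit and Rivat \cite{DMR1}, and for $t(n^3)$ by Spiegelhofer \cite{Sp2}. Drmota, Mauduit and Rivat \cite{DMR2} proved that $t(n^2)$ is normal, and conjectured the same for $t(P(n))$ when $d\ge3$. M\"ullner \cite{Mu} extended their theorem to digital functions.

These results concern fixed lags. Sun and Winterhof \cite[Problem 5]{SW} asked for upper bounds on the correlation measures of $t$ along squares and other polynomials. Winterhof \cite[Conjecture 2]{Wi} conjectured that $C_k=o(N)$ along squares for all $k\ge2$. It turns out that degree two is the exception.

\begin{theorem}\label{th:main}
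Let $a\colon\N\to\{\pm1\}$ be automatic and let $u(n)=a(P(n))$.
\begin{enumerate}[(i)]
\item If $d\ge3$ and $a$ is uniform, then $u$ is pseudorandom. More precisely, for every $k$ there is $\eta>0$ with $Q_k(u,N)\ll N^{1-\eta}$.
\item If $d=2$, then $u$ is not pseudorandom. More precisely, there is $k_0$ with $\max_{k\le k_0}C_k(u,N)\gg N$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:squares}
Let $u(n)=t(n^2)$. If $k=2$ or $k$ is odd, then $Q_k(u,N)\ll N^{1-\eta}$ for some $\eta>0$. If $k\ge4$ is even, then $C_k(u,N)\gg N$.
\end{theorem}

We prove this upper bound for every uniform sequence $(-1)^{b(n)}$ with $b$ digital, along every quadratic polynomial. For larger alphabets we obtain the following.

\begin{theorem}\label{th:blocks}
Let $b$ be a digital function in base $q$, and let $m'$ be coprime to $q-1$ and to $\gcd\{b(n):n\in\N\}$. Let $k\ge1$ and $\epsilon>0$. There is $\eta>0$ such that
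\[
\#\{n<N: b(P(n+D_i))\equiv r_i \pmod{m'}\text{ for }1\le i\le k\}=\frac{N}{(m')^k}+O(N^{1-\eta})
\]
uniformly for all residues $r_i$ and all distinct $D_i\in[N]$, provided that $d\ge3$ or that all $D_i\le N^{1-\epsilon}$.
\end{theorem}

The choice $D_i=i-1$ proves the conjecture of Drmota, Mauduit and Rivat, for all such digital functions. For squares, the theorem extends M\"ullner's result from fixed lags to lags up to $N^{1-\epsilon}$, and Theorem~\ref{th:squares} shows that $\epsilon$ cannot be removed. The case $k=1$ answers Gelfond's third problem. M\"ullner and Shubin \cite{MSh} report a very recent preprint that claims a solution of that problem. We have not seen it, and we claim no priority for $k=1$.

\subsection{Outline of the proof}
The upper bounds come from the following estimate for exponential sums.

\begin{theorem}\label{th:sums}
Let $a_1,\ldots,a_k$ be automatic sequences in arbitrary bases, with $a_1$ uniform. If $d\ge3$, there is $\eta>0$ such that
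\begin{equation}\label{eq:sums}
\sum_{n<N}\e(\theta n)\prod_{i=1}^k a_i(P(n+D_i))\ll N^{1-\eta}
\end{equation}
uniformly for $\theta\in\R$ and distinct $D_1,\ldots,D_k\in[N]$. If $d=2$ and the bases are equal, the same holds for distinct $D_i\le N^{1-\epsilon}$, for each fixed $\epsilon>0$.
\end{theorem}

\begin{lemma}\label{le:implies}
Theorems~\ref{th:main}(i) and~\ref{th:blocks} follow from Theorem~\ref{th:sums}.
\end{lemma}
\begin{proof}
The indicator of a progression in $[N]$ can be written as $\int_0^1\varphi(\theta)\e(\theta n)\,d\theta$ with $\int_0^1|\varphi|\ll\log N$. This gives Theorem~\ref{th:main}(i). For Theorem~\ref{th:blocks}, detect the congruences by additive characters modulo $m'$. The trivial characters give the main term. Every other term has a uniform factor by Lemma~\ref{le:digital}, and we number that factor first.
\end{proof}

Our starting point is Spiegelhofer's idea \cite{Sp1} of removing blocks of digits by repeated differencing until only a Gowers norm remains. M\"ullner and Shubin \cite{MSh} developed it for several bases. The idea needs each block to depend linearly on the variable that removes it. For a polynomial, the mixed terms appear to impose more conditions than the variables can satisfy.

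We overcome this by using steps $gW^\alpha$, where $W$ is a power of the base and $\alpha$ runs through a set with many differences and few sums, as constructed by Haight and Ruzsa. Multiplication by $W^\alpha$ only shifts digits. Therefore conditions on a small proportion of the digits suffice to lower the degree in every block. A theorem of Maynard provides a small $g$ that satisfies them.

Section~\ref{sec:auto} contains what we need about automatic sequences. In Section~\ref{sec:bounds} we prove a criterion for cancellation that is uniform in the coefficients of the polynomials. Section~\ref{sec:proof} applies it and establishes the lower bounds. General tools are collected in Section~\ref{sec:aux}.

\section{Automatic Sequences}\label{sec:auto}

\begin{lemma}\label{le:digital}
Let $b$ and $m'$ be as in Theorem~\ref{th:blocks}, and let $m'\nmid h$. Then $f(n)=\e(hb(n)/m')$ is uniform.
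\end{lemma}
\begin{proof}
The definition of $b$ gives $f(qn)=f(n)$ and
\begin{equation}\label{eq:split}
f(x+q^sy)=f(x)f(y)\qquad(0\le x<q^{s-m+1}).
\end{equation}
If $f(n)=f(1)^n$ for all $n$, then $f(1)^{q-1}=1=f(1)^{m'}$. Hence $f=1$, contrary to the hypothesis. So there are $E_1,E_2$ with $f(E_1+E_2)\ne f(E_1)f(E_2)$. For $\mathcal E=\{0,E_1,E_2,E_1+E_2\}$ it follows that
\[
\rho=\max_{\theta}\big|\E_{E\in\mathcal E}f(E)\e(\theta E)\big|<1 .
\]
Choose $s$ with $E_1+E_2<q^{s-2m}$, and let $n$ be uniformly distributed in $xq^{sL}+[q^{sL}]$. Condition on which of the lowest $L$ digits of $n$ in base $q^s$ lie in $q^m\mathcal E$, and on the values of all other digits. By \eqref{eq:split}, each of the former digits contributes to $f(n)\e(\theta n)$ an independent factor whose mean has modulus at most $\rho$. Thus
\[
|\E f(n)\e(\theta n)|\le(1-(1-\rho)q^{-s})^L
\]
for all $x$, $L$ and $\theta$, which implies the claim.
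\end{proof}

Let $\mathcal C$ denote complex conjugation. The Gowers norm of a function $H$ on $\Z/Q\Z$ is given by
\[
\norm{H}_{U^K}^{2^K}=\E_{x,h_1,\ldots,h_K}\prod_{\omega\in\{0,1\}^K}\mathcal C^{|\omega|}H(x+\omega\cdot h).
\]
The norm $U^K[N]$ is defined likewise, by averaging over the integer cubes with all vertices in $[N]$. Byszewski, Konieczny and M\"ullner \cite[Theorem A and Section 2.3]{BKM} proved that a uniform automatic sequence $a$ satisfies
\begin{equation}\label{eq:BKM}
\norm{a\mathbf 1_{\mathcal P}}_{U^K[N]}\ll N^{-c}
\end{equation}
for each $K\ge2$, uniformly over all progressions $\mathcal P\subseteq[N]$.

\begin{lemma}\label{le:gowers}
Let $a$ be automatic and uniform, and let $K\ge2$. Let $1\le\lambda\ll1$ and $0\le x_0\ll Q$ be integers, and let $\mathcal I\subseteq[Q]$ be an interval. Regard $H(I)=\mathbf 1_{\mathcal I}(I)a(\lambda I+x_0)$, $I\in[Q]$, as a function on $\Z/Q\Z$. Then $\norm H_{U^K}\ll Q^{-c}$.
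\end{lemma}
\begin{proof}
By the triangle inequality we may assume that $\mathcal I$ is shorter than $Q/2$. Then every cube modulo $Q$ with vertices in $\mathcal I$ is an integer cube. Apply \eqref{eq:BKM} to $\mathcal P=\lambda\mathcal I+x_0$.
\end{proof}

A block of digits can be recovered exactly from an approximation and a bounded amount of extra information. For an integer $x$ we call $c_L=\floor{4\{x/q^L\}}$ its \emph{carry} at $L$. Note that $c_0=0$.

\begin{lemma}\label{le:carry}
Let $1\le\ell\le L$ and $I=\floor{x/q^{L-\ell}}\bmod q^\ell$. If $\norm{y-x/q^L}<q^{-\ell}/4$, then
\begin{equation}\label{eq:decode}
I=\floor{q^\ell y-\frac{c_{L-\ell}}4+\frac12}\bmod q^\ell,\qquad c_L=\floor{\frac{4I+c_{L-\ell}}{q^\ell}}.
\end{equation}
\end{lemma}
\begin{proof}
We have $q^\ell\{x/q^L\}=I+c_{L-\ell}/4+\delta$ with $0\le\delta<1/4$. Both formulas follow.
\end{proof}

\section{Bounds on Exponential Sums}\label{sec:bounds}

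In this section we show that a product of automatic sequences along polynomials cancels as soon as one block of digits is independent of each single other block.

Fix $q_i$-automatic sequences $a_i$ for $1\le i\le k$, with $|a_i|\le1$ and $a_1$ uniform. Fix also $d\ge2$, $A\ge1$ and $0<\kappa<1$. All constants in this section may depend on these data, but not on the following ones. Let $P_1,\ldots,P_k$ be integer-valued polynomials of degree at most $d$. Let $1\le\Lambda_i\le\Lambda=\floor{A\log N}$ be integers, and let $Y=q_1^{L_0}\ge N^\kappa$ with $L_0\le\Lambda_1$.

For $1\le i\le k$, $1\le L\le\Lambda_i$ and integers $\xi\neq0$, $\xi'$, we call
\begin{equation}\label{eq:test}
\Phi=\frac{\xi P_1}{Y}+\frac{\xi'P_i}{q_i^L}
\end{equation}
a \emph{test polynomial} of \emph{height} $\max(|\xi|,|\xi'|)$. The only excluded case is that $i=1$ and $\xi/Y+\xi'/q_1^L=0$. For $\Phi(n)=\sum_s\Phi_sn^s$ we put $\norm\Phi_N=\max_{s\ge1}N^s\norm{\Phi_s}$.

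\begin{proposition}\label{pr:criterion}
Suppose that
\begin{equation}\label{eq:H}
\norm\Phi_N\ge N^\kappa\quad\text{for every test polynomial $\Phi$ of height at most }N^\kappa.
\end{equation}
Then, uniformly in $\theta$,
\[
\sum_{n<N}\e(\theta n)\prod_{i=1}^k a_i\big(P_i(n)\bmod q_i^{\Lambda_i}\big)\ll N^{1-c}.
\]
\end{proposition}

We assume \eqref{eq:H} for the rest of the section.

\subsection{Frames}
We will average over random multidimensional progressions. Call $\beta\in\R$ \emph{$X$-generic} if $\norm{r\beta}\ge X^{-2}$ for all integers $1\le r\le X$.

\begin{definition}
A \emph{frame of type} $(d_1,\ldots,d_k)$ consists of integers $K\ll1$ and $U\gg N^c$, a map $\sigma\colon\{1,\ldots,\Lambda\}\to\{1,\ldots,K\}$, and a random affine function
\[
n(u)=n_0+h_1u_1+\dots+h_Ku_K
\]
with integer coefficients. We require the following three properties. In (F1) and (F3), the point $u$ is uniformly distributed in $[U]^K$ and independent of the coefficients.
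\begin{enumerate}[(F1)]
\item The law of $n(u)$ is within $O(N^{-c})$ of the uniform law on $[N]$ in total variation.
\item For every realization, every $i$ and every $j\le\Lambda$, regard $P_i(n(u))/q_i^j$ as a polynomial in $u$. Each monomial of degree greater than $d_i$ that contains $u_{\sigma(j)}$ has a coefficient within $O(U^{-d-1})$ of an integer. In $P_1(n(u))/Y$ this holds for all monomials of degree greater than $d_1$.
\item For each $s\le K$ and each test polynomial $\Phi$ of height at most $N^{\kappa/2}$, the number $h_s\Phi'(n(u))$ is $U^{1/10}$-generic with probability $1-O(N^{-c})$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{pr:frame}
There is a frame of type $(1,\ldots,1)$.
\end{proposition}

\subsection{Proof of Proposition~\ref{pr:frame}}
We construct a frame of type $(d,\ldots,d)$ and then lower the type $k(d-1)$ times. Let $C$ be the constant of Lemma~\ref{le:weyl}.

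\begin{lemma}
There is a frame of type $(d,\ldots,d)$.
\end{lemma}
\begin{proof}
Put $R=N^{\kappa/8}$, $T=\floor{N^{1-\kappa/4}}$, $U=\floor{R^{1/C}}$ and $K=1$. Let $n(u)=n_0+hu$, with $(n_0,h)$ uniformly distributed in $[N]\times[T]$. The law of $(n(u),h)$ is within $O(TU/N)$ of the uniform law on $[N]\times[T]$. This gives (F1), and (F2) is vacuous.

Let $\Phi$ have height at most $N^{\kappa/2}$, and let $1\le j\le R$. We claim that
\[
|\E_{n\in[N],h\in[T]}\e(jh\Phi'(n))|<R^{-1/C}.
\]
Otherwise Lemma~\ref{le:weyl} gives $1\le r\le R$ with $\norm{rjs\Phi_s}\le R/(N^{s-1}T)$ for $1\le s\le d$. Then $d!\,rj\Phi$ is a test polynomial of height $O(N^{3\kappa/4})$ with $\norm{d!\,rj\Phi}_N\ll N^{3\kappa/8}$, contrary to \eqref{eq:H}. Now (F3) follows from Lemma~\ref{le:generic}.
\end{proof}

\begin{lemma}
Suppose that there is a frame of type $(d_1,\ldots,d_k)$, and that $\nu=d_i\ge2$. Then there is a frame of the type obtained by replacing $d_i$ with $\nu-1$.
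\end{lemma}
\begin{proof}
Write $q=q_i$, $X=U^{1/10}$ and $G=\lceil X^3\rceil$. Let $\epsilon>0$ be a constant that is small in terms of the constants of the given frame. In expressions $N^{O(\epsilon)}$ the implied constant does not depend on $\epsilon$.

Lemma~\ref{le:haight} provides $\Pi$ and $\cA\subseteq[\Pi]$ such that $\cA-\cA$ meets all residue classes modulo $\Pi$, while the $\nu$-fold sumset $\nu\cA$ meets at most $\epsilon\Pi$ of them. For each integer $\ell$ choose $\alpha(\ell)\in\cA$ with
\begin{equation}\label{eq:cover}
\ell-\alpha(\ell)\in-\cA+\Pi\Z .
\end{equation}
Put $w=\floor{\epsilon\Lambda/\Pi}$, $W=q^w$ and $V=\floor{W^{1/(d+1)}}$. Then $V\gg N^c$ and $W^\Pi\le N^{O(\epsilon)}$.

\emph{Choice of a multiplier.} Fix a realization of the given frame. Let $\gamma$ run through the coefficients of the monomials of degree $\nu$ in $P_i(n(u))$. List the numbers
\begin{equation}\label{eq:list}
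\gamma W^{-z}\qquad(z\in-\nu\cA+\Pi\Z,\quad -\nu\Pi\le z\le\Lambda/w+1)
\end{equation}
and
\begin{equation}\label{eq:list2}
\gamma W^z/Y\qquad(0\le z\le\nu\Pi)
\end{equation}
as $\vartheta_1,\ldots,\vartheta_J$. The sparsity of $\nu\cA$ and the bound $\Pi\le\epsilon\Lambda/w$ give
\[
J\ll_d K^d(\epsilon\Lambda/w+\Pi)\le 2K^d\epsilon\Lambda/w.
\]
So $J$ is bounded independently of $N$, and $W^J\le N^{O(\epsilon)}$. Define
\[
\varpi(g)=\prod_{l=1}^J\max\big(0,1-W^2\norm{g^\nu\vartheta_l}\big).
\]
Apply Lemma~\ref{le:maynard} to the numbers $p^\nu\vartheta_l$, with $\delta=1/(2W^2)$. It gives $G_0\le N^{O(\epsilon)}$ such that for every integer $p$ there is $1\le g_0<G_0$ with $\varpi(pg_0)\ge2^{-J}$. We use this for $1\le p\le G/G_0$. Each product $pg_0$ arises from at most $G_0$ values of $p$, so
\begin{equation}\label{eq:mass}
\E_{g\in[G]}\varpi(g)\gg G_0^{-2}.
\end{equation}

Choose $g\in[G]$ at random, with probability proportional to $\varpi(g)$. Choose $b\in[U]^K$ uniformly and independently. The new frame has the variables $v_{s,\alpha}\in[V]$, for $s\le K$ and $\alpha\in\cA$. It is obtained by the substitution
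\begin{equation}\label{eq:subst}
u_s=b_s+g\sum_{\alpha\in\cA}W^\alpha v_{s,\alpha}.
\end{equation}
To the position $j$ we assign the variable with index $\sigma^*(j)=(\sigma(j),\alpha(\lceil j/w\rceil))$.

\emph{Verification of (F1).} We have $0\le u_s-b_s\le GN^{O(\epsilon)}\le U^{1/2}$. Hence, conditionally on the old frame and on $g$, the point $u$ in \eqref{eq:subst} is uniformly distributed in $[U]^K$ up to $O(U^{-1/2})$ in total variation. This gives (F1).

\emph{Verification of (F2).} The substitution turns a monomial in $u$ into an integer polynomial in $v$ with coefficients $O(U^d)$. A monomial covered by the old property (F2) therefore contributes $O(1/U)=O(V^{-d-1})$ modulo $1$ to each new coefficient. Moreover, monomials containing $v_{\sigma^*(j)}$ arise only from monomials containing $u_{\sigma(j)}$. So it remains to treat the contribution of degree $\nu$ from the monomials of degree $\nu$ in $P_i(n(u))$.

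Put $\ell=\lceil j/w\rceil$. In $P_i(n(u))/q^j$, such a contribution to a monomial containing $v_{\sigma^*(j)}$ is a bounded integer multiple of
\[
\gamma g^\nu W^{\alpha(\ell)+\alpha_2+\dots+\alpha_\nu}q^{-j}=q^{\ell w-j}\cdot g^\nu\gamma W^{-z},\qquad z=\ell-\alpha(\ell)-\alpha_2-\dots-\alpha_\nu,
\]
with $\alpha_2,\ldots,\alpha_\nu\in\cA$. By \eqref{eq:cover}, the number $\gamma W^{-z}$ occurs in \eqref{eq:list}. Since $\varpi(g)>0$ and $q^{\ell w-j}$ is an integer less than $W$, the contribution is $O(1/W)=O(V^{-d-1})$ modulo $1$. If $i=1$, the list \eqref{eq:list2} deals in the same way with all monomials of degree $\nu$ in $P_1(n(u))/Y$.

\emph{Verification of (F3).} We must show that $gW^\alpha\beta$ is $V^{1/10}$-generic with probability $1-O(N^{-c})$, where $\beta=h_s\Phi'(n(u))$. As in the proof of (F1), we may take $u$ uniformly distributed and independent of $g$ and the old frame. Condition on the old frame and on $u$. By the old property (F3) we may assume that $\beta$ is $X$-generic.

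For $1\le j\le X^{1/2}$ and every real $\vartheta$ we have
\[
|\E_{g\in[G]}\e(\vartheta g^\nu+j\beta g)|<X^{-1/(2C)}.
\]
Otherwise, as $\nu\ge2$, Lemma~\ref{le:weyl} would give $1\le r\le X^{1/2}$ with $\norm{rj\beta}\le X^{1/2}/G<X^{-2}$.

The function $\max(0,1-W^2\norm x)$ has nonnegative Fourier coefficients with sum $1$. Thus $\varpi$ is a convex combination of functions $\e(\vartheta g^\nu)$. By \eqref{eq:mass}, our random $g$ satisfies
\[
|\E\e(jgW^\alpha\beta)|\ll G_0^2X^{-1/(2C)}\le V^{-1}\qquad(1\le j\le V).
\]
Here we take $\epsilon$ so small that the last inequality holds and $VW^\Pi\le X^{1/2}$. Lemma~\ref{le:generic} completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:criterion}}
Denote the summand by $F(n)$, and take a frame of type $(1,\ldots,1)$. By (F1) it suffices to bound $\E F(n(u))$. Let $\epsilon>0$ be small in terms of the constants of this frame. Put $w=\floor{\epsilon\log N}$ and $Q=q_1^w$.

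\emph{Blocks.} For each $i$, cut $(0,\Lambda_i]$ into $O(1)$ intervals $(L-\ell,L]$ with integer endpoints and $\ell\le w$. We call them blocks. For $i=1$ we let $(L_0-w,L_0]$ be one of them, and call it the \emph{main block}. The letter $B$ runs through the other blocks, for all $i$. Their number $K'$ is bounded, and $K'\ge2$ for small $\epsilon$.

If $B$ has the data $i,L,\ell$, put $Q_B=q_i^\ell$ and $s(B)=\sigma(L)$. Let $\theta_B$ and $\beta_B$ be the coefficients of the linear monomial $u_{s(B)}$ in
\[
y_B=P_i(n(u))/q_i^L\qquad\text{and}\qquad y_0=P_1(n(u))/Y,
\]
respectively.

Let $0<|\xi|<Q$ and $|\xi'|<Q_B$. Then \eqref{eq:test} is a test polynomial. Indeed, if $i=1$, then $B$ is disjoint from the main block, so $\xi/Y+\xi'/q_1^L=0$ would force $|\xi|\ge Q$ or $|\xi'|\ge Q_B$. Differentiating $\Phi(n(u))$ with respect to $u_{s(B)}$ and using (F2), we get
\[
h_{s(B)}\Phi'(n(u))\equiv\xi\beta_B+\xi'\theta_B+O(N^{O(\epsilon)}U^{-2})\pmod1 .
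\]
There are $N^{O(\epsilon)}$ triples $(B,\xi,\xi')$. By (F3), with probability $1-O(N^{-c})$ all of them satisfy
\begin{equation}\label{eq:indep}
\norm{\xi\beta_B+\xi'\theta_B}\ge\tfrac12U^{-1/5}.
\end{equation}
We fix such a realization of the frame.

Next we give each $B$ its own variable $v_B\in[V]$, where $V=\floor{U^{1/2}}$. Put $u_s=b_s+\sum_{s(B)=s}v_B$ with $b\in[U]^K$. This changes the average by $O(U^{-1/2})$. So it suffices to bound the average over $v$ for each fixed $b$. By (F2) we have, modulo $1$,
\begin{equation}\label{eq:linear}
y_B\equiv y_B^*+\theta_Bv_B+O(1/U),\qquad y_0\equiv y_0^*+\sum_B\beta_Bv_B+O(1/U),
\end{equation}
where $y_B^*$ does not depend on $v_B$ and $y_0^*$ is constant.

\emph{Classes.} Cut $\R/\Z$ once into $10Q_B$ equal arcs and once into $10K'$ equal arcs. Partition the range of $v_B$ into classes, according to the arc of the first kind that contains $\theta_Bv_B$ and the arc of the second kind that contains $Q\beta_Bv_B$. Put $x_B=\floor{Q\beta_Bv_B}\bmod Q$.

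For a class $S$, let $M_S$ be the majorant \eqref{eq:fejer}, with $R=Q_B$, centred at the midpoint of its first arc. Put $m_S=\E_{v_B\in[V]}M_S(\theta_Bv_B)+1/Q_B$. We claim that
\begin{equation}\label{eq:flat}
\sum_Sm_S\ll1,\qquad \Pr(v_B\in S,\ x_B=x)\ll\frac{m_S}Q\quad\text{for all }x.
\end{equation}
The first bound holds because the $10Q_B$ majorants add up to an absolute constant. For the second, the condition $x_B=x$ confines $\beta_Bv_B$ to an arc of length $1/Q$. Multiply $M_S(\theta_Bv_B)$ by the majorant of that arc, and expand the latter into frequencies $|\xi|<Q$. The frequency $\xi=0$ contributes $O(m_S/Q)$. By \eqref{eq:indep} and the bound for a geometric sum, the others contribute $O(U^{1/5}/V)=O(1/(QQ_B))$ in total. This proves \eqref{eq:flat}.

Restrict $v$ to a product of nonempty classes $\prod_BS_B$. By \eqref{eq:linear} there are approximations
\[
\tilde y_B=y_B^*+\text{const},\qquad \tilde y_0=\frac1Q\sum_Bx_B+\text{const}
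\]
with $\norm{\tilde y_B-y_B}<1/(4Q_B)$ and $\norm{\tilde y_0-y_0}<1/(4Q)$.

\emph{Profiles.} For each $i$ there is a homomorphism $\mu_i$ from words of digits to a finite monoid such that $a_i(x)$ is determined by the image of any expansion of $x$, leading zeros allowed. One may take the transition monoid of an automaton for $a_i$. The word of a block $(L-\ell,L]$ consists of the digits of $P_i(n)\bmod q_i^{\Lambda_i}$ at the positions $L-1,\ldots,L-\ell$.

The \emph{profile} of $n$ records the carries of each $P_i(n)$ at the endpoints of its blocks. It also records the images under $\mu_i$ of the words of all blocks except the main one. There are $O(1)$ profiles, and we fix one.

Insert $\tilde y_B$ or $\tilde y_0$, together with the prescribed lower carry, into the first formula of \eqref{eq:decode}. This defines numbers $I_B\in[Q_B]$ and $I_0\in[Q]$. Here $I_B$ does not depend on $v_B$, and
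\[
I_0\equiv\text{const}+\sum_Bx_B\pmod Q.
\]
Apply Lemma~\ref{le:carry} to the blocks in increasing order, starting from $c_0=0$. It shows that $n$ has the given profile if and only if each of these numbers yields the prescribed upper carry and each $I_B$ yields the prescribed monoid element. In that case they are the true values of the blocks. The condition on $I_0$ says that it lies in a certain interval $\mathcal I$.

The profile determines the factors of $F$ with $i\ge2$. In the first factor, we replace the words above and below the main block by shortest words with the same images under $\mu_1$. This shows that the factor equals $a_1(\lambda I_0+x_0)$, where $1\le\lambda\ll1$ and $0\le x_0\ll Q$ do not depend on $v$.

Consequently, on $\prod_BS_B$, the product of $F$ with the indicator of the profile has the form
\[
H\Big(\text{const}+\sum_Bx_B\Big)\prod_Bg_B(v).
\]
Here $H$ is as in Lemma~\ref{le:gowers}, $|g_B|\le1$, and $g_B$ does not depend on $v_B$. We have absorbed $\e(\theta n)$, which is a product of functions of one variable each, into the $g_B$.

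\emph{Conclusion.} Condition each $v_B$ on $S_B$. By \eqref{eq:flat}, Lemma~\ref{le:box} applies with $\Delta_B\ll m_{S_B}/\Pr(S_B)$. Hence these classes and this profile contribute
\[
\ll\norm H_{U^{K'}}^{1/2^{K'}}\prod_Bm_{S_B}\ll N^{-c}\prod_Bm_{S_B}
\]
to the average over $v$. Summing over all classes by \eqref{eq:flat}, and over all profiles, proves the proposition.\qed

\section{Proof of the Main Theorems}\label{sec:proof}

We apply Proposition~\ref{pr:criterion} with $P_i(n)=P(n+D_i)$, after scaling the $a_i$ so that $|a_i|\le1$. We take $A$ so large that $2^\Lambda$ exceeds $N^2$ and all values of $P$ on $[2N]$. Unless stated otherwise $\Lambda_i=\Lambda$, so that the truncation has no effect. Let $p>0$ be the leading coefficient of $P$. Note that $d!\,p\in\Z$.

\begin{lemma}\label{le:check}
Let $0<\kappa\le1/20$ and $N^{1/4}\ll Y\ll N^{13/10}$. Suppose that $d\ge3$ or that all bases are equal. Suppose also that each $i\ge2$ satisfies
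\[
q_i^{\Lambda_i}\ll YN^{-2\kappa}\qquad\text{or}\qquad YN^{1-d+2\kappa}\ll|D_i-D_1|\ll YN^{-2\kappa}.
\]
Then \eqref{eq:H} holds.
\end{lemma}
\begin{proof}
Let $\Phi$ be a test polynomial \eqref{eq:test} of height at most $N^\kappa$. Put $\vartheta=\xi/Y+\xi'/q_i^L$.

Suppose first that $\vartheta\ne0$. Then $d!\,\Phi_d=d!\,p\vartheta=\zeta/Y+\zeta'/q_i^L$ is nonzero, where $\zeta\ne0$ and $\zeta'$ are integers of size $O(N^\kappa)$. This number is not an integer. Otherwise $q_i^L\ll N^\kappa$, and $\zeta q_i^L/Y$ would be a nonzero integer of size $O(N^{2\kappa-1/4})$.

If $|\zeta'|/q_i^L\le1/(2Y)$, then $\norm{d!\,\Phi_d}\ge1/(2Y)$. If not, then $q_i^L\ll YN^\kappa$. In that case the denominator of $d!\,\Phi_d$ is $O(Y^2N^\kappa)$, and it is $O(YN^\kappa)$ if the bases are equal. In all cases $N^d\norm{\Phi_d}\gg N^{2/5-\kappa}$, which suffices.

Now suppose that $\vartheta=0$. Then $i\ge2$ and $q_i^L\ge YN^{-\kappa}$, so the second alternative holds for $i$. We have
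\[
\Phi_{d-1}=dp\,\xi(D_1-D_i)/Y.
\]
Hence $N^{1-d+2\kappa}\ll|\Phi_{d-1}|\ll N^{-\kappa}$, and $\norm\Phi_N\gg N^{2\kappa}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sums}]
For $d\ge3$, take $Y\asymp N^{5/4}$ and $\kappa=1/20$. For $d=2$ we may assume $\epsilon\le1/5$, and we take $Y\asymp N^{1-\epsilon/2}$ and $\kappa=\epsilon/4$. In both cases Lemma~\ref{le:check} and Proposition~\ref{pr:criterion} apply.
\end{proof}

From now on $d=2$.

\subsection{The case of order two or odd order}
Let $f=(-1)^b$ be uniform, where $b$ is digital in base $q$ with block length $m$. We prove \eqref{eq:sums} with $a_1=\dots=a_k=f$, for all distinct lags in $[N]$. As in Lemma~\ref{le:implies}, this gives the upper bound of Theorem~\ref{th:squares}.

For $k=2$, use Lemma~\ref{le:check} with $Y\asymp|D_2-D_1|N^{1/4}$ and $\kappa=1/20$.

Let $k$ be odd, and put $\delta=1/(10k)$. There are $k-1$ gaps between consecutive lags. So for some $\tau\in\{0,3\delta,\ldots,3(k-1)\delta\}$ no gap lies in $(N^\tau,N^{\tau+3\delta}]$. Split the lags into clusters at the gaps larger than $N^\tau$. Some cluster has an odd number $l$ of elements, and we renumber them as $D_1,\ldots,D_l$. Choose $\Lambda'$ with $q^{\Lambda'}\asymp N^{1+\tau+\delta}$, and put $Z=q^{\Lambda'-m}$.

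The numbers $P_1(n),\ldots,P_l(n)$ differ by $O(N^{1+\tau})$. We claim that they have the same quotient on division by $Z$ for all but $O(N^{1-\delta/2})$ values of $n<N$. Indeed, for $n\ge N^{1-\delta/2}$ consecutive values of $P_1$ are $\gg N^{1-\delta/2}$ apart. So each of the $O(N^2/Z)$ relevant multiples of $Z$ spoils $O(N^{\tau+\delta/2})$ such values of $n$.

If $\floor{x/Z}=\floor{x'/Z}$, then $b(x)-b(x')$ does not change when $x$ and $x'$ are reduced modulo $q^{\Lambda'}$. Since $l-1$ is even, the remaining $n$ satisfy
\[
\prod_{i=1}^lf(P_i(n))=f(P_1(n))\prod_{i=2}^lf(P_i(n))f(P_1(n))=f(P_1(n))\prod_{i=2}^lf\big(P_i(n)\bmod q^{\Lambda'}\big).
\]
We may therefore take $\Lambda_2=\dots=\Lambda_l=\Lambda'$. Put $Y\asymp N^{1+\tau+2\delta}$ and $\kappa=\delta/2$. The first alternative of Lemma~\ref{le:check} holds for $2\le i\le l$, and the second holds for $i>l$. Proposition~\ref{pr:criterion} gives \eqref{eq:sums}.

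\subsection{Proof of Theorem~\ref{th:main}(ii)}
Let $a$ be $q$-automatic and let $R$ be a large constant. Let $D$ be the largest power of $q$ not exceeding $N/(4R)$. We use the $R^2$ lags $i+2jD$ with $i,j\in[R]$, and we let $n<M=\floor{\epsilon D}$.

Call $n$ \emph{good} if $z=\floor{P(n+i)/D}$ is the same for all $i\in[R]$. As $P$ is eventually increasing, the number of other $n<M$ is $O(R(M^2/D+1))$. This is at most $M/2$ if $\epsilon$ is small in terms of $R$ and $P$. For good $n$ write $P(n+i)=Dz+r_i$. Then
\[
P(n+i+2jD)=D(y_j+4pij)+r_i,\qquad y_j=z+2jP'(n)+4pj^2D\in\N.
\]

The sequences $y\mapsto a(Dy+r)$ with $r\in[D]$ belong to the $q$-kernel of $a$, which is finite. The vector-valued sequence formed by all kernel elements is automatic. So it has $O(\ell)$ factors of length $\ell$ \cite[Corollary 10.3.2]{AS}. The array $(u(n+i+2jD))_{i,j}$ is determined by one kernel element for each $i$ and one factor of length $4pR^2$ for each $j$. Thus the good $n$ produce at most $(O(R^2))^R\le2^{R^2}/4$ different arrays, if $R$ is large.

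Suppose that for every nonempty subset of our lags the correlation sum over $n<M$ has modulus less than $2^{-R^2}M$. Expanding the indicator of an array, we see that each array occurs for fewer than $2^{1-R^2}M$ values of $n$. Then there are fewer than $M/2$ good $n$, a contradiction. Hence $\max_{k\le R^2}C_k(u,N)\ge2^{-R^2}M\gg N$.\qed

\subsection{The case of even order at least four}
We complete the proof of Theorem~\ref{th:squares}. Write $k=4\ell$ or $k=4\ell+2$ with $\ell\ge1$. Put $I_2=\emptyset$ in the first case and $I_2=\{0,1\}$ in the second. Let $I_1=\{8s+1,8s+2:s\in[\ell]\}$, and let $I_0$ be the symmetric difference of $I_1$ and $I_2$. These three sets have even sizes, which add up to $k$. Every integer lies in an even number of them.

The function $G_j(y)=\prod_{i\in I_j}t(y+ji)$ has an even number of factors. For each $h$ it is therefore determined by $y\bmod2^h$, outside $O_k(1)$ residue classes. In particular it has a mean value $\gamma_j$.

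We have $t(y)t(y+1)=(-1)^{s+1}$ if $2^s$ is the largest power of $2$ dividing $y+1$. So this product has mean $-1/3$, and the same follows for $t(y)t(y+2)$. Thus $\gamma_2\in\{1,-1/3\}$. Also $G_1(y)=(t(y+1)t(y+2))^\ell$ unless $8\mid y+2$. Hence $|\gamma_1|\ge1/3-1/4>0$.

Let $D$ be the largest power of $2$ not exceeding $N/8$. We use the $k$ lags $i+jD$ with $j\in\{0,1,2\}$ and $i\in I_j$. Let $n<M=\floor{\epsilon D}$ and $z=\floor{n^2/(2D)}$. For all but $O_k(\epsilon M+1)$ values of $n$ we have $(n+i)^2=2Dz+r_i$ with $r_i\in[2D]$ for all $i$ that occur. For these $n$,
\[
t\big((n+i+jD)^2\big)=t(r_i)\,t(z+jn+ji+j^2D/2).
\]
In the product over all lags the factors $t(r_i)$ cancel, and so do the factors $t(z)$ from $j=0$. What remains is
\[
G_1(z+n+D/2)\,G_2(z+2n+2D).
\]

The level sets of $z$ in the real interval $[0,M)$ are $O(\epsilon M+1)$ intervals. Their lengths decrease and are at most $\sqrt{2D}$. So $(z,n)$ takes each value modulo $2^h$ for $4^{-h}M+O(\epsilon M+\sqrt D)$ values of $n$. The same then holds for $(z+n,z+2n)$. The correlation sum over $n<M$ is therefore
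\[
\gamma_1\gamma_2M+O_k\big(2^{-h}M+4^h(\epsilon M+\sqrt D)\big).
\]
We choose first $h$ large and then $\epsilon$ small, and obtain $C_k(u,N)\gg N$.\qed

\section{Auxiliary Results}\label{sec:aux}

\subsection{Weyl sums}
The following standard form of Weyl's inequality is the case of the circle in \cite[Theorem 8.6 and the erratum]{GT}. It includes polynomials in one variable.

\begin{lemma}\label{le:weyl}
There is $C=C(d)\ge1$ with the following property. Let $R$ be large in terms of $d$, and let $N_1,N_2\ge R$. Let $\varphi(x,y)=\sum\varphi_{s,l}x^sy^l$ be a real polynomial of degree at most $d$ with
\[
|\E_{x\in[N_1],y\in[N_2]}\e(\varphi(x,y))|\ge R^{-1/C}.
\]
Then there is an integer $1\le r\le R$ such that $\norm{r\varphi_{s,l}}\le RN_1^{-s}N_2^{-l}$ for all $(s,l)\ne(0,0)$.
\end{lemma}

\subsection{Fej\'er majorants}
For an integer $R\ge1$, the multiple
\begin{equation}\label{eq:fejer}
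x\mapsto\frac{\pi^2}{4R}\sum_{|j|<R}\Big(1-\frac{|j|}R\Big)\e(j(x-x_0))
\end{equation}
of the Fej\'er kernel is nonnegative. It is at least $1$ on the arc of length $1/R$ centred at $x_0$.

\begin{lemma}\label{le:generic}
Let $X\ge1$, and let $\beta$ be a real random variable with $|\E\e(j\beta)|\ll X^{-2}$ for $1\le j\le X^3$. Then $\beta$ is $X$-generic with probability $1-O(1/X)$.
\end{lemma}
\begin{proof}
Two majorants \eqref{eq:fejer} with $R=\floor{X^2}$ give $\Pr(\norm{r\beta}<X^{-2})\ll X^{-2}$ for each $1\le r\le X$. Sum over $r$.
\end{proof}

\subsection{Small fractional parts}
The next result is a special case of Maynard's theorem \cite[Theorem 1.1]{Ma}. It is essential for us that the exponent is linear in $J$.

\begin{lemma}\label{le:maynard}
For each $\nu\ge1$ there is $C_\nu$ with the following property. Let $\delta>0$ be small in terms of $\nu$ and $J$, and let $\vartheta_1,\ldots,\vartheta_J\in\R$. Then there is an integer $1\le g<\delta^{-C_\nu J}$ with $\norm{g^\nu\vartheta_l}\le\delta$ for all $l$.
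\end{lemma}

\subsection{Many differences and few sums}
The following sets come from a construction of Haight \cite{Ha} that was developed by Ruzsa \cite{Ru}. For this form of the statement see Nathanson \cite{Na}.

\begin{lemma}\label{le:haight}
For all $\nu\ge1$ and $\epsilon>0$ there are $\Pi\ge1$ and $\cA\subseteq\Z/\Pi\Z$ such that $\cA-\cA=\Z/\Pi\Z$ and the $\nu$-fold sumset satisfies $|\nu\cA|<\epsilon\Pi$.
\end{lemma}

\subsection{The box inequality}

\begin{lemma}\label{le:box}
Let $K\ge2$, and let $v_1,\ldots,v_K$ be independent random variables with finite ranges. Let $x_s=x_s(v_s)\in\Z/Q\Z$ take each value with probability at most $\Delta_s/Q$. Let $|H|\le1$ and $|g_s|\le1$, where $g_s(v)$ does not depend on $v_s$. Then
\[
\Big|\E H(x_1+\dots+x_K)\prod_sg_s(v)\Big|\le\Delta_1\cdots\Delta_K\norm H_{U^K}^{1/2^K}.
\]
\end{lemma}
\begin{proof}
Apply the Cauchy--Schwarz inequality once in each variable. This bounds the $2^K$-th power of the left side by
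\[
\E\prod_{\omega\in\{0,1\}^K}\mathcal C^{|\omega|}H(x_1^{\omega_1}+\dots+x_K^{\omega_K}),
\]
where $x_s^0$ and $x_s^1$ are independent copies of $x_s$. Fix all $x_s^1$. Write the expectation over each $x_s^0$ as a uniform average, weighted by a density that is at most $\Delta_s$. Each density, and each factor with $\omega\ne0$, is independent of some $x_s^0$. So the same inequality, now for uniform variables, bounds the expression by $\Delta_1\cdots\Delta_K\norm H_{U^K}$. Since all $\Delta_s\ge1$, the lemma follows.
\end{proof}

\end{document}
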